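# Gains from Trade in Complement-Free Markets

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a market with any number of subadditive buyers and any number of multi-item sellers with superadditive costs. We show that if each agent's type is independent across items, then a Bayesian incentive compatible, individually rational, budget-balanced mechanism obtains 1/18 of the first-best gains from trade. Previous constant guarantees required additive agents or a single seller. For XOS buyers and additive sellers we obtain 1/6, where 1/44 was known for one buyer and one seller. If the buyers' values may be correlated across the $n$ items, the worst-case ratio of first best to second best is $\Theta(\log n)$. The lower bound holds for a single submodular buyer.

## 1. Model and results

### Model

There are $n$ items, partitioned among the sellers. A *trade* is a buyer–item pair. An *allocation* $S$ is a set of trades using each item at most once. The feasible allocations form an arbitrary nonempty downward-closed family $\mathcal F$.

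Agent $a$ can trade the items in $I_a$, and $S_a\subseteq I_a$ is the set he buys or sells in $S$. His payoff $u_a(t_a,A)$ is his value for $A$ if he is a buyer, and minus his cost if he is a seller. Values and costs are nonnegative and vanish on $\emptyset$. The private types $t_a$ have finite supports and are independent across agents.

- A payoff is *subadditive* if $u(A\cup B)\le u(A)+u(B)$ for disjoint $A,B$. For a seller, this means that costs are superadditive.
- It is *XOS* if, for each $A$, some additive function equals $u$ at $A$ and is at most $u$ on subsets of $A$. Submodular payoffs are XOS, and XOS payoffs are subadditive.
- An agent has *independent items* if $t_a=(t_{a,i})_{i\in I_a}$ has independent coordinates and $u_a(t_a,A)$ depends only on the coordinates in $A$.

All payoffs in this paper are subadditive. Hence the gains from trade $W(t,S)=\sum_a u_a(t_a,S_a)$ are subadditive over any partition of $S$.

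Utilities are quasilinear. Payments are made to the mechanism, so a seller's payment is typically negative. The *first best* is
$$\mathrm{FB}=\mathbb E\max_{S\in\mathcal F}W(t,S).$$
The *second best* $\mathrm{SB}$ is the largest $\mathbb EW$ over mechanisms that are Bayesian incentive compatible (BIC), interim individually rational (IR), and have nonnegative expected total payment.

Requiring exact balance at every profile does not change $\mathrm{SB}$ [17]. Suppose there are $N$ agents, with interim payments $\pi_a(t_a)$ of mean $\bar\pi_a$. Charge agent $a$ instead
$$\pi_a(t_a)-\tfrac1{N-1}\sum_{b\ne a}(\pi_b(t_b)-\bar\pi_b)-\tfrac1N\sum_b\bar\pi_b .$$
These charges sum to zero and preserve BIC and IR.

### Best previous results

Myerson and Satterthwaite [2] showed that $\mathrm{SB}<\mathrm{FB}$ in general.

**Single-parameter agents.** Deng, Mao, Sivan and Wang [3] gave the first constant ratio for bilateral trade. Liu, Qin, Ren and Wang [4] found the tight fraction 1/2. Constant and then tight bounds for matching markets appear in [5, 6, 7].

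**Additive multidimensional agents.** Cai, Goldner, Ma and Zhao [8] gave an $O(\log^2n)$ approximation to $\mathrm{SB}$ for one constrained-additive buyer and single-item sellers. The strongest result is due to Bergemann, Cai, Wang, Wu and Xu.

> **Theorem A** ([9], main theorem). Suppose that values and costs are nonnegative and additive over trades, feasibility is downward closed, and types are finitely supported and independent across agents. Then $\mathrm{FB}\le2\,\mathrm{SB}$. Correlation within an agent's type is allowed.

**Non-additive agents.** Rubinstein, Tan and Zhou [10] treat *one additive seller* and XOS buyers, all with independent items. They obtain 1/44 of $\mathrm{FB}$ for one buyer and a constant fraction for many buyers (see the accounts in [7, 9]).

These results leave open whether a constant fraction is attainable in general complement-free markets. To my knowledge, this was unknown even for one submodular buyer with independent items facing single-item sellers. It was also unknown whether Theorem A extends, with any constant, to submodular buyers.

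### New results

Assign to each side of the market a number $\kappa$:

| Payoffs on that side | $\kappa$ |
|---|---|
| additive, with arbitrary correlation across items | 0 |
| XOS, with independent items | 4 |
| subadditive, with independent items | 8 |

**Theorem 1.** For any numbers of buyers and sellers and any downward-closed $\mathcal F$,
$$\mathrm{FB}\le(2+\kappa_{\rm buyers}+\kappa_{\rm sellers})\,\mathrm{SB}\le18\,\mathrm{SB}.$$

For XOS buyers and additive sellers, the fraction is 1/6. This improves the 1/44 of [10] while allowing many sellers and correlated costs. The mechanisms of [10] are simpler than ours.

**Theorem 2.** Let the buyers be subadditive, with arbitrary correlation across items. Let the sellers have superadditive costs and independent items.

**(a)** Every such market satisfies $\mathrm{FB}\le(8\lceil\log_2n\rceil+14)\,\mathrm{SB}$.

**(b)** For infinitely many $n$, some such market satisfies $\mathrm{FB}\ge\frac1{64}(\log_2 n)\,\mathrm{SB}$ and $\mathrm{FB}>0$. It has $n$ single-item sellers and one buyer, whose valuations are coverage functions and hence monotone submodular.

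Thus Theorem A does not extend to submodular buyers, and independence cannot be dropped from Theorem 1.

### Approach

The starting point is the idea behind the burn identity of Ganesh, Thomas and Weinberg [1]. They view a transaction fee protocol as a menu of allocations, each with a price called the *burn*. A miner, or a coalition of all agents, then acts as one multi-item buyer choosing from this menu.

We turn one side of the market into such a menu and let the other side choose from it jointly. The difficulty is to obtain the menu truthfully without paying information rent. Lemma 3 does this at the cost of one item per agent and a factor of four. Its dual is the miner's problem of [1] with a multidimensional user: earn enough profit against an arbitrary burn schedule. In Section 4, the virtual-value form of their reduction recovers the lost item.

Surrogate types come from black-box reductions in Bayesian mechanism design [11]. Separating one item from the rest and charging an entry fee comes from multi-item revenue maximization [12, 13].

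We use one probabilistic tool. For an event $A$ in a finite product probability space, let $A\square A$ be the set of $\omega$ with disjoint coordinate sets $R,R'$ such that each of $\omega_R$ and $\omega_{R'}$ alone forces $A$.

> **Theorem B** (van den Berg–Kesten–Reimer inequality [14]). $\Pr[A\square A]\le\Pr[A]^2$.

## 2. Removing the rent on all but one item

Consider one agent whose type $\omega$ has a product law $\mu$, with full support on a finite set $\Omega=\prod_{i\in I}\Omega_i$.

An *option* is a pair $o=(s,R)$, consisting of a *surrogate* $s\in\Omega$ and a *piece* $R\subseteq I$. The agent's payoff is $f(\omega;s,R)$. We assume only that it depends on $\omega$ through $\omega_R$ and is zero when $R=\emptyset$. The *charge* of an option is the surrogate's entire payoff:
$$\chi(s,R)=f(s;s,R).$$

A *screening mechanism* maps each report to a lottery over options and a payment, and is truthful and IR.

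A *splitting* is a 4-tuple of disjoint, possibly empty subsets of $I$ that covers all but at most one item. Picking a uniformly random entry of a splitting gives a law on pieces. Let $\Delta$ be the convex hull of these laws.

**Lemma 3.** There are a screening mechanism and $d=(d_s)_{s\in\Omega}\in\Delta^\Omega$ such that, when $\omega\sim\mu$:

1. option $(s,R)$ is chosen with probability $\mu(s)d_s(R)$;
2. the expected payment is at least the expected charge.

**Proof.** It suffices to satisfy condition 1 for $R\neq\emptyset$. Whenever the piece is empty, we can redraw $s$ with probability proportional to $\mu(s)d_s(\emptyset)$. This changes no payoff or charge.

*Step 1: duality.* For a screening mechanism, let $\lambda(o)$ be the probability of option $o$. Consider all vectors
$$\Big(\big(\lambda(s,R)-\mu(s)d_s(R)\big)_{s,\,R\ne\emptyset},\ \gamma\Big),\qquad \gamma\le\mathbb E[\text{payment}-\chi],$$
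as the mechanism, $d$ and $\gamma$ vary. They form a nonempty polyhedron. We must show that it contains $0$.

If it does not, some linear functional $(g,\eta)$ has negative supremum on it. Since $\gamma$ is unbounded below, $\eta\ge0$. By IR, $\gamma$ is bounded above, so we may perturb $\eta$ to be positive and then rescale to $\eta=1$. Set $g(s,\emptyset)=0$ and define
$$\beta=g-\chi,\qquad \Pi=\sup_{\text{mechanisms}}\mathbb E[\text{payment}+\beta(o)],\qquad G(s)=\min_{\text{splittings}}\sum_{l=1}^4 g(s,R^l).$$
Thus $\Pi\ge0$ is the optimal profit of a monopolist who must burn $-\beta(o)$ to provide $o$. The supremum of the functional equals $\Pi-\frac14\mathbb EG$. We obtain a contradiction by proving $\mathbb EG\le4\Pi$.

*Step 2: entry fees.* Let $U(\omega)=\max_o\,[f(\omega;o)+\beta(o)]$. Fix $x>0$, and offer each option with a nonempty piece at price $x-\beta(o)$. The agent buys when $U\ge x$, and each sale earns profit $x$. Therefore
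$$\Pr[U\ge x]\le\Pi/x.\tag{1}$$

*Step 3: disjoint pieces.* Define
$$D(\omega)=\max_{R\cap R'=\emptyset}\min\{g(\omega,R),g(\omega,R')\}\ \ge0 .$$
If $\omega'$ agrees with $\omega$ on $R$, then
$$U(\omega')\ge f(\omega';\omega,R)+\beta(\omega,R)=g(\omega,R).$$
Hence $\{D\ge x\}\subseteq\{U\ge x\}\square\{U\ge x\}$. Theorem B and (1) give
$$\mathbb ED\le\int_0^\infty\min\{1,\Pi^2/x^2\}\,dx=2\Pi.\tag{2}$$

*Step 4: choosing a splitting.* Fix $\omega$. If $g(\omega,I)\le D(\omega)$, use $(I,\emptyset,\emptyset,\emptyset)$.

Otherwise, take an inclusion-minimal $R$ with $g(\omega,R)>D(\omega)$. It is nonempty, so pick $i\in R$. Minimality gives $g(\omega,R\setminus\{i\})\le D(\omega)$. The definition of $D$ gives $g(\omega,I\setminus R)\le D(\omega)$. Use $(R\setminus\{i\},I\setminus R,\emptyset,\emptyset)$, which omits only $i$.

In both cases $G(\omega)\le2D(\omega)$. By (2), $\mathbb EG\le4\Pi$. ∎

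## 3. Proof of Theorem 1

### Choosing jointly from a menu

Let $\mathcal Q$ be one side of the market. A *menu* is a downward-closed family of allocations together with a subadditive function $\psi$ on it, with $\psi(\emptyset)=0$. In the language of [1], allocation $S$ burns $-\psi(S)$.

Fix the types of $\mathcal Q$. For $J\subseteq\mathcal Q$, let
$$\widehat W(J)=\max_S\Big[\psi(S)+\sum_{b\in J}u_b(t_b,S_b)\Big],$$
where $S$ ranges over menu allocations in which no agent of $\mathcal Q\setminus J$ trades.

**Lemma 4.** There is a randomized, dominant-strategy truthful, IR mechanism for $\mathcal Q$ such that, at every type profile,
$$\mathbb E\Big[\psi(S)+\sum_{b}\text{payment}_b\Big]\ge0,\qquad \mathbb E\Big[\psi(S)+\sum_b u_b(t_b,S_b)\Big]\ge\tfrac12\widehat W(\mathcal Q).$$
If $\psi$ is XOS, the factor $\frac12$ can be replaced by $1$.

**Proof.** Choose $J\subseteq\mathcal Q$ independently of the reports and run VCG on $J$. That is, select a maximizer for $\widehat W(J)$ and leave each $b\in J$ the utility $\widehat W(J)-\widehat W(J\setminus\{b\})$. This is truthful and IR, and
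$$\psi(S)+\sum_b\text{payment}_b=\widehat W(J)-\sum_{b\in J}\big(\widehat W(J)-\widehat W(J\setminus\{b\})\big).\tag{3}$$

If $\psi$ is XOS, take $J=\mathcal Q$. Let $\alpha$ be an additive function supporting $\psi$ at $S$. Deleting the trades of $b$ shows that
$$\widehat W(\mathcal Q)-\widehat W(\mathcal Q\setminus\{b\})\le u_b(t_b,S_b)+\alpha(\text{trades of }b\text{ in }S).$$
The right sides sum to $\widehat W(\mathcal Q)$, so (3) is nonnegative.

In general, draw $\rho\in[\frac12,1]$ with density $\rho^{-2}$, and put each agent in $J$ independently with probability $\rho$. Let $F(\rho)=\mathbb E[\widehat W(J)\mid\rho]$, which is nondecreasing. Subadditivity gives $\widehat W(J)+\widehat W(\mathcal Q\setminus J)\ge\widehat W(\mathcal Q)$, so $F(\frac12)\ge\frac12F(1)$. This proves the second inequality.

Given $\rho$, the sum on the right of (3) has expectation $\rho F'(\rho)$. So (3) has expectation
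$$\int_{1/2}^1\frac{F(\rho)-\rho F'(\rho)}{\rho^2}\,d\rho=2F(\tfrac12)-F(1)\ge0.\qquad∎$$

### Turning one side into a menu

**Proposition 5.** Let $\mathcal P$ be a side of the market whose agents have independent items. Let $\mathcal F_{\mathcal P}$ consist of the feasible allocations in which each agent of $\mathcal P$ trades at most one item. Then
$$\mathrm{FB}(\mathcal F)\le8\,\mathrm{SB}(\mathcal F)+\mathrm{FB}(\mathcal F_{\mathcal P}).$$
If the payoffs on side $\mathcal P$ are XOS, then $8$ can be replaced by $4$. The other side $\mathcal Q$ may have arbitrary correlation across items.

**Proof.** The mechanism has two stages.

1. Each $a\in\mathcal P$ goes through his own screening mechanism and receives an option $(s_a,R_a)$. These mechanisms use independent randomness.
2. Apply Lemma 4 to $\mathcal Q$. The menu consists of all $S\in\mathcal F$ with $S_a\subseteq R_a$ for every $a\in\mathcal P$, and $\psi(S)=\sum_{a\in\mathcal P}u_a(s_a,S_a)$.

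The function $\psi$ is subadditive. It is XOS if the payoffs on side $\mathcal P$ are.

*Choosing the screening mechanisms.* The value of an option depends on how the other agents are screened, so we need a fixed point. Let $\mu_a$ be the prior of $a$, and let $d=(d_a)_{a\in\mathcal P}$ lie in the polytope $\prod_a\Delta_a^{\Omega_a}$.

Define $f_a^d(\omega;s,R)$ as the expectation of $u_a(\omega,S_a)$ in stage 2 when:

- agent $a$ holds $(s,R)$;
- every other $a'\in\mathcal P$ independently holds $(s',R')$ with probability $\mu_{a'}(s')d_{a',s'}(R')$;
- the types of $\mathcal Q$ are drawn from their priors.

Since $S_a\subseteq R$, this payoff satisfies the assumptions of Lemma 3. It is continuous in $d$.

Let $\Phi_a(d)$ be the set of $d'_a$ for which some screening mechanism for $f^d_a$ satisfies both conclusions of Lemma 3. This set is nonempty by the lemma. It is convex, because all constraints are linear in the lotteries, the payments and $d'_a$.

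The correspondence also has a closed graph. The constraints are continuous, and the payments lie in a fixed bounded set: IR bounds them above, and conclusion 2 with full support then bounds them below.

Kakutani's theorem gives $d$ with $d_a\in\Phi_a(d)$ for every $a$. Use the corresponding screening mechanisms.

*Incentives and budget.* At the fixed point, $f_a^d$ is the true interim payoff of $a$ when the others are truthful. So the mechanism is BIC and IR for $\mathcal P$. The menu does not depend on the reports of $\mathcal Q$, so Lemma 4 gives the same for $\mathcal Q$.

By IR and conclusion 2 of Lemma 3,
$$\mathbb E\sum_{a\in\mathcal P}u_a(t_a,S_a)\ \ge\ \mathbb E\sum_{a\in\mathcal P}\text{payment}_a\ \ge\ \mathbb E\,\psi(S).$$
Lemma 4 now shows that the expected total payment is nonnegative. It also shows that the expected gains from trade are at least $\frac12\mathbb E\widehat W(\mathcal Q)$, or $\mathbb E\widehat W(\mathcal Q)$ in the XOS case.

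*Comparison with the first best.* The profile $\tilde t=(s_{\mathcal P},t_{\mathcal Q})$ has the prior law. Given $\tilde t$, independently for each $a\in\mathcal P$, draw a splitting from a mixture representing $d_{a,s_a}$ and apply a uniformly random cyclic shift. Call the result $(R_a^1,\dots,R_a^4)$. For each $l$, the pieces $(R^l_a)_a$ have the same conditional law as those in the mechanism. Let $\widehat W^l$ be the corresponding value of $\widehat W(\mathcal Q)$.

Let $S^*$ be efficient for $\tilde t$. Put a trade of $S^*$ into $S^l$ if its item lies in $R_a^l$, where $a$ is its agent on side $\mathcal P$. The remaining trades form an allocation $S^0\in\mathcal F_{\mathcal P}$. By subadditivity,
$$W(\tilde t,S^*)\le\sum_{l=0}^4W(\tilde t,S^l)\le W(\tilde t,S^0)+\sum_{l=1}^4\widehat W^l.$$
Taking expectations gives $\mathrm{FB}(\mathcal F)\le\mathrm{FB}(\mathcal F_{\mathcal P})+4\,\mathbb E\widehat W(\mathcal Q)$, which proves the claim. ∎

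**Proof of Theorem 1.** Apply Proposition 5 in turn to each side with $\kappa>0$. Shrinking the feasible family cannot increase $\mathrm{SB}$, so
$$\mathrm{FB}(\mathcal F)\le(\kappa_{\rm buyers}+\kappa_{\rm sellers})\,\mathrm{SB}(\mathcal F)+\mathrm{FB}(\mathcal F').$$
Here $\mathcal F'\subseteq\mathcal F$ is downward closed, and in it each agent is additive or trades at most one item. All payoffs are therefore additive on $\mathcal F'$. Theorem A gives $\mathrm{FB}(\mathcal F')\le2\,\mathrm{SB}(\mathcal F')\le2\,\mathrm{SB}(\mathcal F)$. ∎

## 4. Correlated buyers: the upper bound

### Virtual costs

Let a scalar cost $c$ take values $\gamma_1<\dots<\gamma_m$, with cumulative probabilities $q_1<\dots<q_m$ and $q_0=0$. Its quantile function is $C(x)=\gamma_l$ on $(q_{l-1},q_l]$. Let $K$ be the lower convex envelope of $(0,0)$ and the points $(q_l,q_l\gamma_l)$. The *ironed virtual cost* $\tau(\gamma_l)$ is the slope of $K$ on $(q_{l-1},q_l)$. It follows from the definition that
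$$\tau\ge c,\qquad\int_0^x\tau(C(\xi))\,d\xi=K(x)\le xC(x).\tag{4}$$

We use Myerson's payment characterization [15]. In a BIC, IR mechanism, a single-item seller's interim sale probabilities satisfy $x_1\ge\dots\ge x_m$. With $x_{m+1}=0$, his expected receipts are at least
$$\sum_l(x_l-x_{l+1})\,q_l\gamma_l.\tag{5}$$
Every nonincreasing $x$ can be implemented with equality. If $x$ depends only on $\tau$, then (5) equals $\mathbb E[x\tau]$.

Now suppose a designer has finitely many options $o$, each buying with probability $y_o$ and giving her a reward $r_o$. By maximizing $r_o-y_o\tau$ pointwise, she earns expected profit
$$\mathbb E\big(\max_o\,[r_o-y_o\tau]\big)^+.\tag{6}$$
This is the procurement form of the Myerson-in-Range rule of [1].

### Recovering the omitted item

In the setting of Section 2, let each item have a cost $c_i(\omega_i)$, with ironed virtual cost $\tau_i(\omega_i)$. Add a *marked* piece $i^*$ for each item $i$. Given numbers $y(s,i)\in[0,1]$, set
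$$f(\omega;s,i^*)=-y(s,i)\,c_i(\omega_i),\qquad\chi(s,i^*)=-y(s,i)\,\tau_i(s_i).$$
A *full splitting* is an 8-tuple of possibly empty pieces that partition $I$, at most one of them marked. Here $i^*$ counts as $\{i\}$.

**Lemma 6.** Lemma 3 holds with marked pieces and full splittings.

**Proof.** Steps 1–3 are unchanged, except that we now need $\mathbb EG\le8\Pi$. The maximum defining $U$ includes marked options, while $D$ uses only unmarked pieces.

In Step 4, include the omitted item as a marked piece. This gives $G\le2D+H$, where $H(\omega)=\max_i g(\omega,i^*)^+$. By (2), it suffices to show $\mathbb EH\le4\Pi$.

Fix $T>2\Pi$ and define
$$h_i(\omega_i)=\max_s\,[\beta(s,i^*)-y(s,i)\tau_i(\omega_i)],\qquad U_i(\omega_i)=\max_s\,[\beta(s,i^*)+f(\omega;s,i^*)].$$
Taking $s=\omega$ shows that $h_i(\omega_i)\ge g(\omega,i^*)$.

Apply (6) to the options $(s,i^*)$, with rewards $\beta-T$. It gives a list of priced options for item $i$ with expected profit $\mathbb E(h_i-T)^+$. Delete the entries with $\text{price}+\beta-T<0$. The profit does not fall: types who chose a surviving entry keep it, and the other types now contribute a nonnegative amount. Each surviving entry gives the agent utility at most $U_i-T$.

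Offer the union of these lists. The event $E_i=\{U_{i'}<T\text{ for all }i'\ne i\}$ is independent of $\omega_i$. It contains $\{U<T\}$, so it has probability at least $\frac12$ by (1). On $E_i$ all other lists give negative utility, and the agent chooses as he would from list $i$ alone. Every entry has nonnegative profit, so
$$\Pi\ge\tfrac12\sum_i\mathbb E(h_i-T)^+.$$
Hence $\mathbb EH\le T+\sum_i\mathbb E(h_i-T)^+\le T+2\Pi$. Let $T\downarrow2\Pi$. ∎

Write $v(S)$ for the buyers' total value and $\tau(S)$ for the total virtual cost of the items sold.

**Proposition 7.** Let the sellers be additive with independent items, and let the buyers be subadditive. Then
$$V:=\mathbb E\max_{S\in\mathcal F}\,[v(S)-\tau(S)]\le8\,\mathrm{SB}.$$

**Proof.** Use the mechanism of Proposition 5, with $\mathcal P$ the sellers and with Lemma 6 in place of Lemma 3. An item in an unmarked piece contributes $-c_i(s_i)$ to $\psi$. A marked item contributes $-\tau_i(s_i)$.

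The interim payoff of a marked option has the required form, with $y(s,i)$ the probability that $i$ is sold. Each option's charge is again the seller's expected contribution to $\psi$. So the fixed-point, incentive and budget arguments apply unchanged. Since $\psi$ is additive, the expected gains from trade are at least $\mathbb E\widehat W(\mathcal Q)$.

In the final comparison, let $S^*$ maximize $v-\tau$ at the surrogate profile. The eight pieces now partition all of $S^*$, and $\psi\ge-\tau$ by (4). Therefore $\sum_{l=1}^8\widehat W^l\ge v(S^*)-\tau(S^*)$, which gives $8\,\mathbb E\widehat W(\mathcal Q)\ge V$. ∎

### Proof of Theorem 2(a)

By Proposition 5, we lose at most $8\,\mathrm{SB}$ by allowing each seller to sell at most one item. In this restricted market the sellers are additive, with independent costs.

We bound its first best using dyadic quantile classes, as in [8, 16]. Write $c_i=C_i(\xi_i)$, with the $\xi_i$ independent and uniform. Let $r=\lceil\log_2n\rceil$ and
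$$J_0=\{i:\xi_i\le2^{-r}\},\qquad J_l=\{i:2^{-l}<\xi_i\le2^{1-l}\}\quad(1\le l\le r).$$
By subadditivity, the restricted first best is at most the sum of the expected optimal gains from these classes.

*Classes $l\ge1$.* Items in $J_l$ cost at least $p_i=C_i(2^{-l})$. The set $J_l$ has the same law as $J_l'=\{i:\xi_i\le2^{-l}\}$. Let $S$ maximize $v-p$ using items of $J'_l$, chosen as a function of $J'_l$ and the buyers' types only. The class contributes at most $\mathbb E[v(S)-p(S)]$. By (4), $\mathbb E[\tau_i\mid i\in J'_l]\le p_i$. So the contribution is at most $\mathbb E[v(S)-\tau(S)]\le V\le8\,\mathrm{SB}$.

*Class $0$.* Let $Z_i\ge0$ be the optimal gain from item $i$ alone. This class contributes at most $\sum_i\mathbb E[Z_i\mathbf 1_{i\in J_0}]$. Independently of $(Z_i,\xi_i)$, no other item lies in $J_0$ with probability at least $(1-1/n)^{n-1}\ge1/e$. So the contribution is at most $e\,\mathbb E\max_iZ_i$. Theorem A, applied to allocations with at most one trade, bounds this by $2e\,\mathrm{SB}$.

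In total, $\mathrm{FB}\le(8+8r+2e)\,\mathrm{SB}\le(8r+14)\,\mathrm{SB}$. ∎

## 5. Correlated buyers: the lower bound

We prove Theorem 2(b). Each buyer type has its own block of sellers, and trading efficiently with them requires a subsidy. Almost any profit made on one type must be returned as rent to the next type.

### The market

Fix an integer $L\ge2$ and set
$$\varepsilon=4^{-L},\quad m=L^24^L,\quad n=Lm,\quad\nu=2\varepsilon m=2L^2,$$
$$w_k=(mL)^k,\quad\sigma_k=w_k/\nu,\quad M=2nw_L,\quad B=nM.$$

The items form blocks $A_1,\dots,A_L$ of size $m$, and each item has its own seller. Item $i\in A_k$ costs $c_i=B-\sigma_kz_i$. The $z_i$ are independent copies of $z\in\{1,4^{-1},\dots,4^{-L}\}$, where
$$\Pr[z=1]=2\varepsilon,\qquad\Pr[z\ge4^{-l}]=4^l\varepsilon\quad(1\le l\le L).$$
Thus $\mathbb Ez=(7+3L)\varepsilon/4$.

The buyer has type $k\in\{1,\dots,L\}$ with probability $\zeta/w_k$, where $\zeta$ is a normalizing constant. Let $\mathrm{cr}(S)$ be the number of pairs of items of $S$ that lie in different blocks. Type $k$ has valuation
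$$v_k(S)=B|S|+w_k\mathbf 1[S\cap A_{<k}\ne\emptyset]-M|S\cap A_{>k}|-M\,\mathrm{cr}(S).$$

This is a weighted coverage function, with three kinds of elements:

- one element of weight $w_k$, covered by every item of $A_{<k}$;
- for each pair of items in different blocks, an element of weight $M$ covered by either item;
- for each item $i$, a private element of weight $B-M(n-m)-M\mathbf 1[i\in A_{>k}]\ge0$.

Giving type $k$ the whole block $A_k$ shows that
$$\mathrm{FB}\ge\sum_k\frac{\zeta}{w_k}\,\sigma_km\,\mathbb Ez\ge\tfrac38\zeta L^2.\tag{7}$$

### Bounding the second best

Fix a BIC, IR mechanism with nonnegative expected total payment. Let $U_k$ be the interim utility of type $k$, and let
$$X_k=\Pr[S\cap A_{\le k}\ne\emptyset\mid\text{report }k].$$
For $i\in A_k$, define $\hat c_i=B-\sigma_k\mathbf 1[z_i=1]$.

*Sellers.* We claim that
$$\mathbb E\,c(S)+L\,\mathbb E[\text{sellers' receipts}]\ge(L+1)\,\mathbb E\,\hat c(S).\tag{8}$$
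By (5) and linearity, it suffices to check one seller in a block $A_k$ who sells at price $B-\sigma_k4^{-l}$ exactly when $z\ge4^{-l}$. The terms in $B$ cancel, and the claim becomes
$$\mathbb E\big[z\,\mathbf 1_{z\ge4^{-l}}\big]+L\,4^{-l}\Pr[z\ge4^{-l}]\le2(L+1)\varepsilon.$$
For $l=0$ this is an equality. For $l\ge1$ the left side is at most $\mathbb Ez+L\varepsilon=\frac74(L+1)\varepsilon$. This proves (8).

Add $L$ times the expected total payment to the gains from trade, and apply (8). This gives
$$\mathbb EW\le(L+1)\,\mathbb E[v_k(S)-\hat c(S)]-L\,\mathbb E\,U_k.\tag{9}$$

*The first term.* Let $N_k$ be the number of items in $A_k$ with $z_i=1$. For nonempty $S$, the quantity $v_k(S)-\hat c(S)$ is at most:

- $0$, if $S$ meets two blocks or lies in a block after $A_k$, by the choice of $M$;
- $w_k+m\sigma_{k-1}\le w_k+w_k/L$, if $S$ lies in a block before $A_k$;
- $\sigma_kN_k\le w_k+\sigma_k(N_k-\nu)^+$, if $S\subseteq A_k$.

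The variable $N_k$ is binomial with mean $\nu$, so $\sigma_k\mathbb E(N_k-\nu)^+\le\sigma_k\sqrt\nu\le w_k/L$. Hence
$$\mathbb E[v_k(S)-\hat c(S)\mid k]\le w_k(X_k+2/L).\tag{10}$$

*The second term.* For every $S$ and $k<L$,
$$v_{k+1}(S)-v_k(S)\ge(w_{k+1}-w_k)\,\mathbf 1[S\cap A_{\le k}\ne\emptyset].$$
Type $k+1$ can report $k$, and $U_k\ge0$. Therefore
$$U_{k+1}\ge(w_{k+1}-w_k)X_k\ge w_{k+1}(X_k-1/L).\tag{11}$$

*Conclusion.* Substituting (10), (11) and $U_1\ge0$ into (9) gives
$$\frac{\mathbb EW}{\zeta}\le(L+1)\sum_{k=1}^L\Big(X_k+\frac2L\Big)-L\sum_{k=1}^{L-1}\Big(X_k-\frac1L\Big)\le5L+1\le6L.$$
Together with (7), this gives $\mathrm{FB}\ge\frac L{16}\,\mathrm{SB}$. Finally, $\log_2n=2L+3\log_2L\le4L$. ∎

## 6. Scope

As in [9], the priors are finitely supported and the positive results are existence theorems. I make no claim of efficient computation. The best constant in Theorem 1 remains open, and it is at least 2 by [4]. Theorem 2(b) also applies when both sides may be non-additive and correlated, but I do not prove a matching upper bound for that case.

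## References

1. A. Ganesh, C. Thomas, S. M. Weinberg. Characterizing off-chain influence proof transaction fee mechanisms. arXiv:2512.02354.
2. R. Myerson, M. Satterthwaite. Efficient mechanisms for bilateral trading. *J. Econ. Theory*, 1983.
3. Y. Deng, J. Mao, B. Sivan, K. Wang. Approximately efficient bilateral trade. STOC 2022.
4. Z. Liu, Y. Qin, Z. Ren, Z. Wang. Second-best bilateral trade is 1/2 efficient. arXiv:2606.03849.
5. M. Babaioff, A. Rubinstein, X. Tan, K. Wang. Approximating gains-from-trade in matching markets. arXiv:2604.00129.
6. X. Bei, B. Li, W. Wu, S. Zhou. Second-best gains from trade in matching markets. arXiv:2609.18724. Also Z. Liu, Y. Qin, Z. Wang, arXiv:2609.30702.
7. X. Bei, W. Wu, S. Zhou. The power of simple mechanisms: a tight $e$-approximation for gains from trade in matching markets. arXiv:2609.37997.
8. Y. Cai, K. Goldner, S. Ma, M. Zhao. On multi-dimensional gains from trade maximization. SODA 2021.
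9. D. Bergemann, Y. Cai, K. Wang, J. Wu, R. Xu. Second-best trade is half efficient in multidimensional markets. arXiv:2611.14489.
10. Rubinstein, Tan, Zhou. Approximately efficient multidimensional bilateral trade. 2026.
11. J. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. SODA 2011. Also X. Bei, Z. Huang, SODA 2011.
12. M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
13. A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015. Also Y. Cai, M. Zhao, Simple mechanisms for subadditive buyers via duality, STOC 2017.
14. D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.*, 2000.
15. R. Myerson. Optimal auction design. *Math. Oper. Res.*, 1981.
16. R. Colini-Baldeschi, P. Goldberg, B. de Keijzer, S. Leonardi, S. Turchetta. Fixed price approximability of the optimal gain from trade. WINE 2017.
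17. T. Börgers, P. Norman. A note on budget balance under interim participation constraints: the case of independent types. *Economic Theory*, 2009.
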